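\documentclass[a4paper,10pt,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}

\title[Planar Graphs with Bounded Degrees]{Asymptotic Enumeration of Planar Graphs\\ with Bounded Vertex Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every sufficiently large $\Delta$, the number of labelled planar graphs with $n$ vertices and maximum degree at most $\Delta$ is asymptotic to $c\,n^{-7/2}\rho^{-n}n!$. The same holds if the degrees are restricted to any finite or infinite set $D$ that has $\min D\le 3$ and no gap below an absolute constant, and the degree counts then satisfy a central limit theorem. These results come from a stability theorem: the asymptotic formula of Gim\'enez and Noy persists, with analytically varying constants, under every weak local interaction. The proof uses no exact solution of the restricted classes. It combines mobiles with a convergent cluster expansion, which is carried through the decomposition into $3$-connected components.
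\end{abstract}

\maketitle

\section{Introduction and Results}

The subject of this paper is the enumeration of planar graphs under restrictions on their vertex degrees. Our graphs are simple and labelled. Unlike a planar map, a planar graph does not come with an embedding, and this makes it much harder to count. Maps were enumerated by Tutte \cite{Tutte} in 1963. The number $G_n$ of planar graphs with $n$ vertices was estimated only four decades later, when Gim\'enez and Noy \cite{GN}, building on \cite{BGW}, proved that
\[
G_n\sim c\,n^{-7/2}\rho^{-n}n!,\qquad \rho^{-1}\approx 27.2269 .
\]

For maps, the effect of a degree restriction is well understood. Collet, Drmota and Klausner \cite{CDK} showed that rooted maps with vertex degrees in any set $D\not\subseteq\{1,2\}$ have the same subexponential factor $n^{-5/2}$ as unrestricted ones, and that their degree counts are asymptotically normal. For graphs, which carry no root, the corresponding factor is $n^{-7/2}$. We prove the counterpart of their theorem for graphs when the set of degrees has no early gap.

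\begin{theorem}\label{Th1}
There is an absolute constant $\Delta_0$ with the following property. Let $D$ be a set of positive integers such that $d_0=\min D\le 3$ and $\{d_0,\dots,\Delta_0\}\subseteq D$. Then the number $G_{D,n}$ of planar graphs with $n$ vertices and all degrees in $D$ satisfies
\begin{equation}\label{eqTh1}
G_{D,n}=c_D\,n^{-7/2}\rho_D^{-n}\,n!\,\bigl(1+O(1/n)\bigr)
\end{equation}
with positive constants $c_D$ and $\rho_D$. The same holds for connected graphs, with another constant in place of $c_D$.

Moreover, for $d\in D$ let $X_n^{(d)}$ be the number of vertices of degree $d$ in a uniformly chosen graph among those counted by $G_{D,n}$. Its mean is $\mu_dn+O(1)$ and its variance is $\sigma_d^2n+O(1)$, where $\mu_d,\sigma_d>0$. The vector $n^{-1/2}(X_n^{(d)}-\mathbb E X_n^{(d)})_{d\in D}$ has a Gaussian limit in $\ell^2$.
\end{theorem}

Allowing isolated vertices only changes $c_D$. Thus \eqref{eqTh1} gives the asymptotic number of planar graphs of maximum degree at most $\Delta$, for every $\Delta\ge\Delta_0$. Our method is perturbative. We do not compute $\Delta_0$, and we do not settle the problem for small $\Delta$ or for arbitrary $D$.

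Formulas of this kind have been obtained for cubic planar graphs \cite{BKLM}, for $4$-regular planar graphs \cite{NRR}, and for planar graphs of minimum degree at least two or three \cite{NR}. Each of them rests on an exactly solved family of maps. Dowden \cite{Dowden} studied planar graphs with general bounds on the degrees by counting arguments, which do not reach the subexponential factor. The limiting degree distribution of unrestricted planar graphs was found in \cite{DGN}, where the question of a central limit theorem was also raised. To our knowledge, \eqref{eqTh1} was not known for any of the finite sets $D$ in Theorem~\ref{Th1}.

The difficulty is the following. A planar graph is built from $3$-connected graphs by replacing edges with networks, and such a replacement changes the degrees at both ends of the edge. A restriction on the degrees therefore turns into an interaction between neighbouring vertices of a $3$-connected planar graph, and no exact solution of such a model is available. We deal with this by treating all weak interactions at once.

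Let $B_r(S)$ be the set of vertices at distance at most $r$ from a vertex or vertex set $S$. For $r\ge1$, we call a complex function $f(G,v)$ \emph{$r$-local} if it only depends on the isomorphism class of the induced graph $G[B_r(v)]$ rooted at $v$. Put
\[
\|f\|_\delta=\sup_{G,v}|f(G,v)|\,e^{-\delta\deg v},
\qquad
G_n(f)=\sum_G\ \prod_{v\in V(G)}\bigl(1+f(G,v)\bigr),
\]
where the sum is over the planar graphs with $n$ vertices and minimum degree at least $d_0$. Let $C_n(f)$ be the same sum over connected graphs.

\begin{theorem}\label{Th2}
For $d_0\in\{1,2,3\}$ and $r\ge1$ there exist $\delta,\theta>0$ such that, uniformly for all $r$-local functions $f$ with $\|f\|_\delta<\theta$,
\[
G_n(f)=c(f)\,n^{-7/2}\rho(f)^{-n}\,n!\,\bigl(1+O(1/n)\bigr).
\]
The same holds for $C_n(f)$, with another function $\tilde c(f)$ in place of $c(f)$. The functions $\rho$, $c$ and $\tilde c$ are analytic, bounded, and bounded away from zero on this ball.
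\end{theorem}

The norm allows the value $f=-1$ at vertices of large degree, so hard constraints are included. Here is a second application.

\begin{theorem}\label{Th3}
For every $r\ge 1$ there is a number $n_r$ with the following property. Let $\mathcal F$ be any family of connected graphs, each of diameter at most $r$ and with at least $n_r$ vertices. Then the number of planar graphs with $n$ vertices and no subgraph in $\mathcal F$ is asymptotic to $c_{\mathcal F}\,n^{-7/2}\rho_{\mathcal F}^{-n}n!$ for some $c_{\mathcal F},\rho_{\mathcal F}>0$. The same is true for induced subgraphs.
\end{theorem}

For instance, this counts the $K_{2,t}$-free planar graphs for all large $t$.

Several ingredients of the proof are borrowed. Expanding $\prod(1+f)$ into clusters is the classical polymer expansion of statistical mechanics. For maps, the reduction of marked patterns to faces appears in the work of Drmota, Hainzl and Wormald \cite{DHW}, where clusters of at most two patterns suffice; see also \cite{Hainzl}. We need clusters of all sizes. They lead to the stuffed maps of Borot \cite{Borot}, whose substitution formula we use. Convergence is proved with the peeling process in the form given by Budd \cite{Budd}, by an argument modelled on the degree estimates of Angel and Schramm \cite{AS}. Infinite systems of equations that record the neighbourhood of a root were used for subcritical graph classes in \cite{DGM,DRR}.

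\bigskip

Section~\ref{sec2} contains three analytic lemmas. In Section~\ref{sec3} we find the singular behaviour of $3$-connected planar graphs with weak cluster weights, by passing through general maps. Section~\ref{sec4} lifts this result to all planar graphs and proves the enumeration formulas. The central limit theorem is derived in Section~\ref{sec5}.

\section{Singular Expansions}\label{sec2}

All power series in this paper have non-negative coefficients and countably many variables. Their arguments and values lie in finite products of copies of $\mathbb C$ and of weighted $\ell^1$ or $\ell^\infty$ spaces. Absolute values and inequalities are taken coordinatewise. We say that a series $F$ \emph{converges near $p_1$} if $F(|p|)$ is finite and bounded in norm for $p$ in a neighbourhood of $p_1$.

By Cauchy's estimates, a locally bounded map into one of our spaces is analytic as soon as its coordinates are. In particular, a series that converges near $p_1$ is analytic there. We use the analytic implicit function theorem in Banach spaces without further comment. The lemmas below adapt familiar facts (see \cite[Chapter~2]{Drmota}) to this setting.

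\begin{lemma}\label{LePos}
Let $\Phi(p,Y)$ be a series, and let the series $Y(p)$ be the solution of $Y=\Phi(p,Y)$ that is obtained by iteration from $0$. Suppose that $p_1\ge0$, that $Y_1=Y(p_1)$ has finite norm, that $\Phi$ converges near $(p_1,Y_1)$, and that $D_Y\Phi(p_1,Y_1)$ has spectral radius less than $1$. Then $Y(p)$ converges near $p_1$.
\end{lemma}

\begin{proof}
In a suitable equivalent norm, $\Phi(p,\cdot)$ is a contraction of a small ball around $Y_1$ for all $p$ close to $p_1$. If $p\ge0$, the iterates that start at $Y_1$ converge to a non-negative fixed point. This fixed point bounds the iterates that start at $0$, and hence it bounds $Y(p)$. For complex $p$, note that $|p|$ is at least as close to $p_1$ as $p$ is.
\end{proof}

\begin{definition}
Let $\cO$ be a set of points that accumulates at $p_0$. A function $F$ has an \emph{$\alpha$-singularity at $p_0$ along $\cO$} if
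\[
F=g+h\,\Theta^{\alpha}
\]
in some neighbourhood of each point of $\cO$ that is close enough to $p_0$. Here $g$, $h$ and $\Theta$ are analytic near $p_0$. The function $\Theta$ is scalar, vanishes at $p_0$ but not on $\cO$, and $\arg\Theta(p)\to0$ as $p\to p_0$ in $\cO$. Powers are principal. If $F$ is a series, we also require that it converges near these points of $\cO$.
\end{definition}

We do not require $h\ne0$, and we freely discard points of $\cO$ that are far from $p_0$. The function $\Theta$ may be multiplied by any analytic function that is positive at $p_0$. So if $p=(z,p')$ with $z$ scalar and $\partial_z\Theta(p_0)<0$, we may take $\Theta=z_*(p')-z$ with $z_*$ analytic. For half-integer $\alpha>0$, an analytic function of $p$ and $\Theta^\alpha$ is again of the form $g+h\Theta^\alpha$, as one sees by separating even and odd powers of $\Theta^\alpha$. If $\alpha>1$, then $F$ and its derivative converge in norm along $\cO$ to $g(p_0)$ and $Dg(p_0)$.

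\begin{lemma}\label{LeInt}
Let $p=(z,p')$ and $\alpha>0$. Suppose that $F$ converges near the points of $\cO$ and that $\partial_zF$ has an $\alpha$-singularity with $\partial_z\Theta(p_0)<0$. Suppose also that, within a neighbourhood of $p_0$, decreasing $z$ maps $\cO\cup\{p_0\}$ into $\cO$. Then $F$ has an $(\alpha+1)$-singularity with the same $\Theta$.
\end{lemma}

\begin{proof}
Take $\Theta=z_*(p')-z$, expand $g$ and $h$ in powers of $\Theta$, and integrate term by term. Near a segment of $\cO$ in the direction of $z$, the result differs from $F$ by a function of $p'$ alone. Evaluating this difference at a fixed $z$ slightly below $z_0$ shows that it is a single analytic function near $p_0'$.
\end{proof}

\begin{lemma}\label{LeImp}
Let $p=(z,p')$. Let $Y(p)$ be analytic near the points of $\cO$, satisfy $\Psi(p,Y(p))=0$ there, and tend to $Y_0$ as $p\to p_0$ in $\cO$. Suppose that $\Psi=g+h\Theta^{3/2}$ has a $3/2$-singularity at $(p_0,Y_0)$ along $\{(p,Y(p)):p\in\cO\}$. Suppose further that, as $p\to p_0$ in $\cO$, the operator $D_Y\Psi(p,Y(p))$ has an invertible limit and $\frac{d}{dz}\Theta(p,Y(p))$ has a negative limit.

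Then there is an analytic function $z_*(p')$ such that $(z_*(p')-z)/\Theta(p,Y(p))$ has a positive limit along $\cO$. Every analytic function of $p$, $Y(p)$ and $\Theta(p,Y(p))^{3/2}$ has a $3/2$-singularity at $p_0$ along $\cO$, with $z_*(p')-z$ in the role of $\Theta$.
\end{lemma}

\begin{proof}
We have $g(p_0,Y_0)=0$, and $D_Yg(p_0,Y_0)$ is invertible. Hence the equation $g+h\zeta=0$ has a unique local solution $Y=\Upsilon(p,\zeta)$. Put $\sigma=\Theta(p,Y(p))^{1/2}$. Then
\[
Y(p)=\Upsilon(p,\sigma^3),\qquad \sigma^2=\Theta\bigl(p,\Upsilon(p,\sigma^3)\bigr).
\]
Differentiating the second equation and letting $p\to p_0$, we see that $\partial_z[\Theta(p,\Upsilon(p,0))]$ is negative at $p_0$. So that equation can be solved for $z$ as an analytic function of $(p',\sigma^2,\sigma^3)$. We get
\[
z=z_*(p')-\sigma^2k(p',\sigma)
\]
with $k$ analytic and $k(p_0',0)>0$. Consequently $\sigma$ is an analytic function of $p'$ and $X=(z_*(p')-z)^{1/2}$ that vanishes for $X=0$. Any analytic function of $(p,\sigma^3)$ is therefore an analytic function of $(p',X)$ with no linear term in $X$. Its even and odd parts give the required representation.
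\end{proof}

\section{Three-Connected Graphs with Cluster Weights}\label{sec3}

\subsection{Cluster Weights}

For a set $U$ of vertices we write $\deg U=\sum_{v\in U}\deg v$. Fix an integer $s\ge1$. Let $T$ be a $3$-connected planar graph and $S\subseteq V(T)$. Link two vertices of $S$ if their distance is at most $2s$. The connected components of this relation are the \emph{clusters} of $S$. Note that the sets $B_s(\Gamma)$ of different clusters $\Gamma$ are disjoint.

The \emph{shape} of a cluster $\Gamma$ is the isomorphism class of $T[B_s(\Gamma)]$, where $\Gamma$ is marked and each vertex is labelled with its degree in $T$. A \emph{cluster weight} $\kappa$ is a complex function on shapes. For $0<\eps\le1$ we use the norm
\[
\|\kappa\|_\eps=\sup_\Gamma\ |\kappa(\Gamma)|\,\eps^{-|\Gamma|}e^{-\eps\deg B_s(\Gamma)} .
\]
Let $K(T,S)$ be the product of $\kappa(\Gamma)$ over the clusters of $S$, and put
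\[
w_\kappa(T)=\sum_{S\subseteq V(T)}K(T,S),\qquad
F(\xi,u,\kappa)=\sum_T w_\kappa(T)\,\frac{\xi^{|V(T)|}u^{|E(T)|}}{|V(T)|!},
\]
where $T$ runs over the labelled $3$-connected planar graphs. For $\xi>0$, let $u_c(\xi)$ be the radius of convergence of $F(\xi,\cdot,0)$. Since $|V(T)|\le|E(T)|\le3|V(T)|$, the function $u_c$ is continuous and strictly decreasing. The aim of this section is the following result.

\begin{proposition}\label{Pro1}
For all $s\ge1$ and $\xi_0>0$ there is $\eps>0$ such that, for the norm $\|\cdot\|_\eps$, the series $F$ has a $5/2$-singularity at $(\xi_0,u_c(\xi_0),0)$ along the points $(\xi,u,0)$ with $0<u<u_c(\xi)$. Here $\Theta=u_*(\xi,\kappa)-u$ and $u_*(\xi,0)=u_c(\xi)$.
\end{proposition}

Parts of $3$-connected graphs cannot be glued together freely. We therefore transfer the weights to general maps, where free gluing is possible, and return to $3$-connected graphs at the end.

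\subsection{Mobile Counting}

For $\ell\ge1$, let $W_\ell(a,b,q)$ count the planar maps whose vertices are properly coloured black and white, rooted at a black corner of a face of degree $2\ell$. Here $a$ and $b$ mark black and white vertices, and $q_k$ marks non-root faces of degree $2k$. The bijection between pointed maps and mobiles \cite{BDG} gives (see also \cite{FG})
\begin{equation}\label{eqW}
(\partial_a+\partial_b)W_\ell=\sum_{j}\binom{\ell}{j}^2R_1^{\ell-j}R_2^{j},
\end{equation}
where
\begin{equation}\label{eqR}
\begin{aligned}
R_1&=a+\sum_{k\ge1}q_k\sum_j\binom kj\binom{k-1}jR_1^{k-j}R_2^j,\\
R_2&=b+\sum_{k\ge1}q_k\sum_j\binom kj\binom{k-1}jR_2^{k-j}R_1^j .
\end{aligned}
\end{equation}
Indeed, the colour of a vertex is the parity of its label in the mobile. The labels around a face form a bridge with steps $\pm1$, and each down-step carries a mobile, which is counted by $R_1$ or $R_2$ according to the parity of its position. In \eqref{eqR} the first step has to go down.

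From now on $a=\xi z$ and $b=z$. Let $q^0$ be given by $q^0_2=1$ and $q^0_k=0$ for $k\neq2$. At $q^0$ the system reads
\[
R_1=a+R_1^2+2R_1R_2,\qquad R_2=b+R_2^2+2R_1R_2 .
\]
It is positive, polynomial, non-linear and strongly connected. By the Drmota--Lalley--Woods theorem \cite[Theorem~2.33]{Drmota}, $R_1$ and $R_2$ have a finite radius of convergence $z_c(\xi)$ in $z$, which is continuous in $\xi>0$, and they are finite and continuous on $\{0<z\le z_c(\xi)\}$. The Jacobian matrix of the right-hand side has spectral radius $1$ for $z=z_c(\xi)$, and less than $1$ for $0<z<z_c(\xi)$. In the latter case we call $(\xi,z)$ \emph{subcritical}.

Put $z_0=z_c(\xi_0)$. Let $a_0$, $b_0$, $W_\ell^0$ and $\beta$ be the values of $a$, $b$, $W_\ell$ and $(\sqrt{R_1}+\sqrt{R_2})^2$ at $(\xi_0,z_0,q^0)$. Given $\lambda>1$, we use the norms
\[
\|q\|=\sum_k|q_k|(\lambda\beta)^k,\qquad \|W\|=\sup_\ell|W_\ell|(\lambda\beta)^{-\ell}.
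\]

\begin{lemma}\label{LeW}
For every $\lambda>1$, the vector $W=(W_\ell)_{\ell\ge 1}$ has a $3/2$-singularity at $(\xi_0,z_0,q^0)$ along the subcritical points with $q=q^0$. Here $\Theta=z_*(\xi,q)-z$ and $z_*(\xi,q^0)=z_c(\xi)$. Moreover, there is a constant $C_\lambda$ such that for all $\ell\ge1$,
\begin{equation}\label{eqWb}
W^0_{\ell+1}\le W_\ell^0<\infty\qquad\text{and}\qquad \beta^\ell\le C_\lambda\lambda^\ell\,W_\ell^0 .
\end{equation}
\end{lemma}

\begin{proof}
For $R_1,R_2\ge0$, the right-hand side of \eqref{eqW} is at most $(\sqrt{R_1}+\sqrt{R_2})^{2\ell}$. By the Cauchy--Schwarz inequality it is at least $1/(\ell+1)$ times this bound. Thus the right-hand sides of \eqref{eqW} and \eqref{eqR}, viewed as series in $p=(a,b,q)$ and $R_1,R_2$, converge near the critical point. By Lemma~\ref{LePos}, $R_1$ and $R_2$ converge near the subcritical points. So does $W$, because $W_\ell\le\max(a,b)(\partial_a+\partial_b)W_\ell$ for non-negative arguments.

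The diagonal entries of the critical Jacobian matrix are less than $1$. So we can solve the second equation of \eqref{eqR} for $R_2$ and obtain one analytic equation $R_1=\phi(p,R_1)$. At the critical point $\phi_{R_1}=1$, while $\phi_{R_1R_1}$, $\phi_a$ and $\phi_b$ are positive. Define $R^*(p)$ by $\phi_{R_1}(p,R^*)=1$, and put $\Theta=R^*-\phi(p,R^*)$. Then $\Theta_a,\Theta_b<0$ at the critical point, and the equation becomes
\[
(R^*-R_1)^2\,k(p,R_1)=\Theta(p),
\]
where $k$ is analytic and positive at the critical point. We have $R_1<R^*$ at subcritical points and $R_1=R^*$ at the points $(\xi,z_c(\xi),q^0)$. Taking square roots shows that $R_1$ and $R_2$ are analytic functions of $(p,\sqrt\Theta)$. So \eqref{eqW} has a $1/2$-singularity. Lemma~\ref{LeInt}, applied in the direction $\partial_a+\partial_b$, gives the first claim. By monotone convergence, $W^0$ is the norm limit of $W$ along the subcritical points.

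Adding an edge that cuts a quadrangle off the root face is an injective operation, and so $W^0_{\ell+1}\le W^0_\ell$. Finally, for small $\tau>0$, the number $W^0_\ell$ is at least $\tau$ times the value of \eqref{eqW} at $(a_0-\tau,b_0-\tau,q^0)$. Choosing $\tau$ small in terms of $\lambda$ gives the last inequality.
\end{proof}

\subsection{Cells}

Let $\fm$ be a planar map with at least one edge; loops and multiple edges are allowed. By Tutte's decomposition theorem \cite{TutteC} (see also \cite{CFKS}), each block of $\fm$ other than a loop or a bridge arises in a canonical way by gluing cycles, bundles of parallel edges and $3$-connected graphs along virtual edges. We call these $3$-connected graphs the \emph{cores} of $\fm$. Their vertices are vertices of $\fm$. Taking products over the cores $T$, put
\[
w_\kappa(\fm)=\prod_Tw_\kappa(T)=\sum_{S\subseteq V(\fm)}K(\fm,S),\qquad
K(\fm,S)=\sum_{(S_T):\ \bigcup_TS_T=S}\ \prod_TK(T,S_T).
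\]

Let $Q$ be the quadrangulation of $\fm$. Its black vertices, white vertices and edges are the vertices, faces and corners of $\fm$, and each face of $Q$ has an edge of $\fm$ as its black diagonal. This construction is a bijection that preserves vertex degrees. Rooting $\fm$ amounts to choosing a black corner of $Q$.

Put $m=2s+4$. Given $S\subseteq V(\fm)$, we cut the sphere along all edges of $Q$ that have no end in $B_m(S)$, where distances are measured in $Q$. The resulting surfaces are the \emph{cells} of $(Q,S)$. A cell that contains no vertex of $S$ is a single quadrangle. The others are marked cells in the following sense.

\begin{definition}
A \emph{marked cell} $\fc$ is a connected oriented surface of genus $0$, glued from properly two-coloured quadrangles, together with a non-empty set $S(\fc)$ of black vertices. We require that all vertices of $B_m(S(\fc))$ are inner vertices and that every inner edge has an end in $B_m(S(\fc))$. The boundary components of $\fc$, if there are any, are its \emph{holes}.
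\end{definition}

Conversely, suppose that quadrangles and marked cells are glued along their boundary edges into a sphere, respecting colours and orientations. Gluing does not change the neighbourhoods of inner vertices, so it does not change the sets $B_m(S(\fc))$. Hence we obtain a pair $(Q,S)$ whose cells are exactly the given ones.

We write $\|\fc\|=\deg B_m(S(\fc))$. Let $\bullet(\fc)$ and $\circ(\fc)$ be the numbers of inner black and inner white vertices, and let $2\ell_1,2\ell_2,\dots$ be the lengths of the holes. Each quadrangle of $\fc$ has a corner in $B_m(S(\fc))$. So there are at most $\|\fc\|$ quadrangles, each with at most two boundary edges, and
\begin{equation}\label{eqsize}
\bullet(\fc)+\circ(\fc)\le4\|\fc\|,\qquad \sum_i\ell_i\le\|\fc\| .
\end{equation}

The next lemma holds because the cores of a map can be recognised locally.

\begin{lemma}\label{LeLoc}
For every marked cell $\fc$ there is a polynomial $K(\fc)$ in the coordinates of $\kappa$, with non-negative coefficients and no constant term, such that $K(\fm,S)$ is always the product of $K(\fc)$ over the marked cells of $(Q,S)$. If $\|\kappa\|_\eps\le1$, then
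\[
|K(\fc)|\le\eps^{|S(\fc)|/2}\,e^{4\sqrt\eps\,\|\fc\|}.
\]
\end{lemma}

\begin{proof}
Call two vertices of $\fm$ \emph{inseparable} if no set of at most two other vertices separates them in $\fm$. We need three facts.

(i) \emph{The vertex sets of the cores are the maximal sets of at least four pairwise inseparable vertices, and two of them share at most two vertices.} Any two vertices of a core are joined by three internally disjoint paths in the core, hence also in $\fm$. Conversely, the decomposition of $\fm$ is a tree-decomposition in which two parts share at most two vertices. So a set of pairwise inseparable vertices lies in one part. If the set has four vertices, then this part is neither a cycle nor a bundle of edges.

(ii) \emph{Two vertices of a core $T$ are adjacent in $T$ if and only if they have two distinct common neighbours in $Q$.} The map $\fm$ arises from $T$ by replacing edges with networks and inserting maps into corners. Each face of $T$ yields one face of $\fm$, which contains the same vertices of $T$. Every other face of $\fm$ meets $V(T)$ in at most one vertex, or in the two ends of an edge of $T$. It remains to recall that two vertices of a $3$-connected plane graph lie on two common faces exactly if they are adjacent.

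(iii) \emph{Two vertices $v,v'$ of $\fm$ are inseparable if and only if no cycle of $Q$ of length at most $4$ has them strictly on opposite sides.} Such a cycle meets $\fm$ in at most two vertices, and these separate $v$ from $v'$. Conversely, let a set $Z$ with $|Z|\le2$ separate them. Then $v$ and $v'$ lie in different faces of the plane graph formed by the edges of $Q$ at $Z$. So a cycle of this graph separates them, and that cycle has at most two black vertices.

Now let $v\in S$. A cycle of length at most $4$ that separates two vertices of the ball $B_{2s+2}(v)$ of $Q$ must meet this ball, and so it lies in $B_m(v)$. By (iii), the embedded graph $Q[B_m(v)]$ thus determines which black vertices of $B_{2s+2}(v)$ are inseparable. By (ii), neighbours in a core are at distance $2$ in $Q$. Hence each core $T\ni v$ has at least four vertices in $B_{2s+2}(v)$, including its whole ball of radius $s+1$ around $v$. By (i) and (ii), $Q[B_m(v)]$ therefore determines the list of cores at $v$, each together with its induced ball of radius $s+1$ around $v$.

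To compute $K(\fm,S)$, we choose for each $v\in S$ a non-empty set of pairs $(v,T)$ with $v\in T$. We link $(v,T)$ and $(v',T')$ if $T=T'$ and $v,v'$ are at distance at most $2s$ in $T$. We then multiply the weights of the resulting clusters and sum over all choices. Linked pairs belong to the same cell. The links can be read off from the balls above: for linked pairs the two balls share at least three vertices, and three common vertices force $T=T'$. The balls also determine the shapes of the clusters. This proves the factorisation.

When two parts of a block are glued along a virtual edge at $v$, the quantity $\deg v-2\ge0$ is additive. Thus $\sum_{T\ni v}(\deg_Tv-2)\le\deg v$. It follows that $v$ lies in at most $\deg v$ cores and that $\sum_{T\ni v}\deg_Tv\le3\deg v$. Therefore
\[
|K(\fc)|\le e^{3\eps\|\fc\|}\prod_{v\in S(\fc)}\bigl((1+\eps)^{\deg v}-1\bigr).
\]
The claim follows from $(1+\eps)^d-1\le\sqrt\eps\,(1+\sqrt\eps)^d$.
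\end{proof}

\subsection{Cell Counting}

\begin{lemma}\label{LeCell}
There is $\eta>0$ such that
\[
\sum_{\fc}\eta^{|S(\fc)|}\,e^{\eta\|\fc\|}\,a_0^{\bullet(\fc)}b_0^{\circ(\fc)}\prod_iW^0_{\ell_i}<\infty ,
\]
where $\fc$ runs over the marked cells rooted at a black corner.
\end{lemma}

\begin{proof}
Let $Q$ be a random rooted quadrangulation, chosen with probability proportional to its weight, which is $a_0$ per black and $b_0$ per white vertex. The total weight is $W_2^0$. Let $o$ be the root vertex. Throughout this proof, $U$ denotes a connected set of vertices of $Q$ that contains $o$. For bond percolation on a fixed $Q$ with parameter $\pi$, let $\mathcal U$ be the vertex set of the open cluster of $o$. Opening a spanning tree of $U$ and closing the edges that leave $U$ shows that
\begin{equation}\label{eqperc}
\mathbb P(\mathcal U=U\mid Q)\ge\pi^{|U|}(1-\pi)^{\deg U}.
\end{equation}

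We explore $Q$ by peeling, starting from the root quadrangle. At each stage the explored part is a surface of genus $0$ with holes. Given this part, the holes are filled independently, a hole of length $2\ell$ by a random map counted by $W^0_\ell$. One step selects a boundary edge and reveals whether it is glued to a new quadrangle or to another edge of the same hole, and to which one. So every step creates one inner edge.

Let $v$ be a boundary vertex on a hole of length $2\ell$, and select the edge to its left. This edge is glued to the edge to the right of $v$ with probability at least $\min(a_0,b_0)W^0_{\ell-1}/W^0_\ell$ if $\ell\ge2$, and with probability $a_0b_0/W_1^0$ if $\ell=1$. In that case $v$ becomes an inner vertex. By \eqref{eqWb}, these probabilities are bounded below by a positive constant.

To explore $\mathcal U$, we peel at $o$ until it is an inner vertex, and then reveal the states of its edges. If an open edge leads from a treated vertex to an untreated one, we treat the latter in the same way, and so on. The number of steps spent on the first $j$ vertices is dominated by a sum of $j$ independent geometric variables, whose law does not depend on $\pi$. Also, $\deg\mathcal U$ is at most twice the total number of steps. Hence there is $\alpha>0$ such that
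\[
\mathbb E\bigl[e^{2\alpha\deg\mathcal U};\,|\mathcal U|=j\bigr]\le2^j
\]
for all $j$ and $\pi$. Choose $\pi=1-e^{-\alpha}$. Then \eqref{eqperc} shows that
\[
\Xi=1+\sum_U(\pi/4)^{|U|}e^{\alpha\deg U}
\]
has finite expectation. Every $U$ satisfies $\alpha\deg U\le|U|\log(4/\pi)+\log\Xi$ and $|B_1(U)|\le|U|+\deg U$. We apply this to $U,B_1(U),\dots,B_m(U)$ and find a constant $A$ such that
\begin{equation}\label{eqball}
\deg B_m(U)\le A\,(|U|+\log\Xi)\qquad\text{for all }U .
\end{equation}

We now turn to the sum in the lemma. A marked cell has at most $2\|\fc\|\le(2/\eta)e^{\eta\|\fc\|}$ black corners. So we may restrict the sum to cells rooted at a vertex of $S(\fc)$, provided that we replace $e^{\eta\|\fc\|}$ by $e^{2\eta\|\fc\|}$. The factors $W^0_{\ell_i}$ count the ways to fill the holes. Each filling gives a pair $(Q,S)$ with $o\in S$, which determines both the cell and the filling. Since there is only one marked cell, $S$ is connected by steps of length at most $2m+2$. Thus $S$ lies in some $U$ with $|U|\le(2m+2)|S|$. Up to a constant factor, our sum is therefore at most
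\[
\mathbb E\sum_U\bigl(2\eta^{1/(2m+2)}\bigr)^{|U|}e^{2\eta\deg B_m(U)} .
\]
If $\eta\le1/(4A)$, then \eqref{eqball} gives $e^{2\eta\deg B_m(U)}\le\Xi\,e^{|U|}e^{-\deg U/(2A)}$. Take $\eta$ so small that also $2e\,\eta^{1/(2m+2)}\le1-e^{-1/(2A)}$. By \eqref{eqperc} with parameter $1-e^{-1/(2A)}$, the sum over $U$ is then at most $\Xi$.
\end{proof}

Let
\[
M(\xi,z,\kappa)=1+\sum_{\fm}w_\kappa(\fm)\,\xi^{|V(\fm)|-1}z^{|E(\fm)|},
\]
where $\fm$ runs over the rooted planar maps with at least one edge.

\begin{lemma}\label{LeM}
If $\eps$ is small enough, then $M$ has a $3/2$-singularity at $(\xi_0,z_0,0)$ along the subcritical points with $\kappa=0$. Here $\Theta=\tilde z(\xi,\kappa)-z$ and $\tilde z(\xi,0)=z_c(\xi)$.
\end{lemma}

\begin{proof}
Let $\widehat W_\ell$ count the spheres that are glued from one $2\ell$-gon, rooted at a black corner, and any number of quadrangles and marked cells. The weights are $a$ and $b$ per black and white vertex, and $K(\fc)$ per marked cell. As in \cite[Section~3]{Borot}, we have
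\begin{equation}\label{eqstuff}
\widehat W=W(a,b,q),\qquad
q_k=q_k^0+\sum_{\fc:\ \ell_1=k}K(\fc)\,a^{\bullet(\fc)}b^{\circ(\fc)}\prod_{i\ge2}\widehat W_{\ell_i}.
\end{equation}
Here $\fc$ runs over the marked cells with a distinguished black boundary vertex, and the hole that contains this vertex is numbered $1$.

To see this, draw inside each marked cell a simple closed curve next to each hole. These disjoint curves cut the sphere into regions, which are arranged in a tree. Some regions are the interiors of the marked cells. Every other region becomes a two-coloured map when its bounding curves are capped with discs; a hole of length $2k$ then turns into a face of degree $2k$. Each vertex is either an inner vertex of one cell or a vertex of exactly one of these maps.

The region of the root polygon gives an arbitrary map counted by $W_\ell$. Each of its non-root faces is a plain quadrangle or a hole of a marked cell. Behind every other hole of that cell lies an arbitrary configuration counted by $\widehat W$, whose root polygon is the capped hole. Rooted objects have no symmetries, so the roots of all faces and holes can be selected by a fixed rule. This proves \eqref{eqstuff}, and shows that $\widehat W$ is the solution obtained by iteration from $0$. Starting instead from the cell that contains the root corner of $Q$, and using Euler's formula, we get
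\begin{equation}\label{eqM}
ab\,(M-1)=\widehat W_2+\sum_{\fc}K(\fc)\,a^{\bullet(\fc)}b^{\circ(\fc)}\prod_{i\ge1}\widehat W_{\ell_i},
\end{equation}
where $\fc$ runs over the marked cells rooted at a black corner.

Take $\eta$ from Lemma~\ref{LeCell}, and let $\lambda=e^{\eta/9}$ and $\sqrt\eps\le\eta/12$. By \eqref{eqWb} we have $(\lambda\beta)^\ell\le C_\lambda\lambda^{2\ell}W^0_\ell$. Hence every vector $\widehat W$ that is close enough to $W^0$ in norm satisfies $|\widehat W_\ell|\le\lambda^{3\ell}W_\ell^0$ for all $\ell$. Suppose also that $\|\kappa\|_\eps\le1$, and that $|a|/a_0$ and $|b|/b_0$ are at most $e^{\eta/12}$. By \eqref{eqsize} and Lemma~\ref{LeLoc}, both $\|q-q^0\|$ and the sum in \eqref{eqM} are then bounded, term by term, by a constant multiple of the sum in Lemma~\ref{LeCell}. So $q$ and the right-hand side of \eqref{eqM}, viewed as series in $(\xi,z,\kappa,\widehat W)$, converge near $(\xi_0,z_0,0,W^0)$.

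For $\kappa=0$ we have $q=q^0$, whatever $\widehat W$ is. Thus, by Lemma~\ref{LeW}, the right-hand side of the equation $\widehat W=W(a,b,q(\xi,z,\kappa,\widehat W))$ has a $3/2$-singularity. At subcritical points with $\kappa=0$ its derivative in $\widehat W$ vanishes, and $\Theta=z_c(\xi)-z$. So Lemmas~\ref{LePos} and~\ref{LeImp} apply to $\widehat W$, and \eqref{eqM} transfers the result to $M$.
\end{proof}

\subsection{From Maps to Three-Connected Graphs}

\begin{proof}[Proof of Proposition~\ref{Pro1}]
By Whitney's theorem, $H=4\xi^{-2}\partial_uF$ counts the rooted $3$-connected maps $T$ with weight $w_\kappa(T)\xi^{|V(T)|-2}u^{|E(T)|-1}$. Since $w_\kappa(\fm)$ is a product over the cores, the classical substitution equations \cite{Tutte,MS,CFKS} remain valid:
\begin{equation}\label{eqdown}
\begin{gathered}
y=zM^2,\qquad M=1+y\,(1+\xi+\xi N),\\
N=y+\frac{\xi N^2}{1+\xi N}+\frac{N^2}{1+N}+H(\xi,N,\kappa).
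\end{gathered}
\end{equation}
The first line says that a map consists of its root block with a map inserted into each corner. The root block is a loop, a bridge, or the root edge together with a plane network, and $N$ counts these networks. The second line says that a network is an edge, a series composition, a parallel composition, or a core whose non-root edges are replaced by networks.

We regard $y$ and $N$ as series in $(\xi,z,\kappa)$. By Lemma~\ref{LeM} and the first line of \eqref{eqdown}, they have $3/2$-singularities with the same $\Theta$ as $M$. In particular, $\partial_zN$ has a finite positive limit at $(\xi_0,z_0,0)$.

Put $\bar u(\xi)=N(\xi,z_c(\xi),0)$. Clearly $\bar u\le u_c$. Suppose that $\bar u(\xi_0)<u_c(\xi_0)$, and fix $\xi=\xi_0$ and $\kappa=0$. Then \eqref{eqdown} expresses $y$, $M$ and $z$ as analytic functions of $N$ near $\bar u(\xi_0)$, with $dz/dN\ne0$. So $M$ is analytic at $z_0$. This contradicts Pringsheim's theorem, because $ab(M-1)=W_2$ has radius of convergence $z_0$ by \eqref{eqW}. As $\xi_0$ was arbitrary, $\bar u=u_c$.

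For non-negative arguments we have $H(\xi,N,\kappa)\le N$. Hence $H$, and with it $F$, converges near every point $(\xi,u,0)$ with $u<u_c(\xi)$ that is close to $(\xi_0,u_c(\xi_0),0)$. Near such a point the equation $N(\xi,z,\kappa)-u=0$ has an analytic solution $z(\xi,u,\kappa)$, whose value at the point itself is subcritical. Since $N$ increases strictly in $z$, this value tends to $z_0$ as $(\xi,u)\to(\xi_0,u_c(\xi_0))$.

We apply Lemma~\ref{LeImp} with $z$ as the unknown and $u$ as the distinguished variable. Its hypotheses hold, since the total derivative of $\Theta$ with respect to $u$ is $-1/\partial_zN$. It follows that
\[
H(\xi,u,\kappa)=u-y-\frac{\xi u^2}{1+\xi u}-\frac{u^2}{1+u}
\]
has a $3/2$-singularity with $\Theta=u_*(\xi,\kappa)-u$. For $\kappa=0$ this function is comparable to $z_c(\xi)-z$, and so $u_*(\xi,0)=u_c(\xi)$. Lemma~\ref{LeInt} now gives the result for $F$.
\end{proof}

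\section{Asymptotic Enumeration}\label{sec4}

We fix $d_0\in\{1,2,3\}$ and $r\ge1$. We use the known asymptotics in the unweighted case: the number of connected planar graphs with minimum degree at least $d_0$ satisfies
\begin{equation}\label{eqknown}
C_n(0)\sim\tilde c_0\,n^{-7/2}\rho^{-n}n!
\end{equation}
for some $\tilde c_0,\rho>0$ that depend on $d_0$. This is due to Gim\'enez and Noy \cite{GN} for $d_0=1$, and to Noy and Ramos \cite{NR} for $d_0=2,3$.

\subsection{Pieces and Types}

A \emph{piece} is a connected planar graph with one pole or with two ordered poles. The poles are unlabelled. All other vertices are called \emph{ordinary}; they are labelled and have degree at least $d_0$. The size $|A|$ of a piece $A$ is its number of ordinary vertices.

Let $\mathcal C$ be the class of all pieces with one pole. Let $\mathcal B$ be the class of those with at least one edge in which the pole is not a cut vertex. A \emph{network} is a piece with two poles such that, once the poles are made adjacent, the graph is planar and neither pole is a cut vertex. So it is a planar network in the usual sense with a member of $\mathcal C$ attached to each of its non-pole vertices. The class $\mathcal N$ of networks is the disjoint union of the single edge $\mathcal E$ and the classes $\mathcal S$, $\mathcal P$, $\mathcal H$ of series, parallel and polyhedral networks. The standard decomposition \cite{Walsh,CFKS} consists of the following rules.

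\begin{itemize}
\item[(C)] A member of $\mathcal C$ is a set of members of $\mathcal B$, glued at their poles.
\item[(B)] A member of $\mathcal B$ is an edge in parallel with a set of members of $\mathcal S\cup\mathcal H$. A member of $\mathcal C$ is attached to the second pole, which becomes ordinary. Any edge at the remaining pole $o$ can play the role of the initial edge, so this rule carries the factor $1/\deg o$.
\item[(S)] A member of $\mathcal S$ is a member of $\mathcal N\setminus\mathcal S$ followed by a member of $\mathcal N$. A member of $\mathcal C$ is attached to their common pole, which becomes ordinary.
\item[(P)] A member of $\mathcal P$ consists of at least two members of $\mathcal E\cup\mathcal S\cup\mathcal H$ in parallel, at most one of them from $\mathcal E$.
\item[(H)] A member of $\mathcal H$ arises from a $3$-connected planar graph $T$ with an oriented edge $o_1o_2$. This edge is deleted, and its ends are the poles. We call the other edges and vertices of $T$ \emph{slots}. Each edge slot receives a network, in either orientation with factor $1/2$. Each vertex slot receives a member of $\mathcal C$.
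\end{itemize}
In (B) and (S) we keep the result only if the new ordinary vertex has degree at least $d_0$. In (H) this condition is automatic. Iterating the rules gives \emph{decomposition trees}. The factors of the trees of a given piece $A$ add up to $1$, and each of these trees has $O(|A|+1)$ nodes.

A vertex of a piece is \emph{pending} if it is within distance $r$ of a pole, and \emph{settled} otherwise. The \emph{type} of a piece consists of its class ($\mathcal C$, $\mathcal B$, $\mathcal E$, $\mathcal S$, $\mathcal P$ or $\mathcal H$, regarded as disjoint) and the isomorphism class of the graph with poles that is induced on the vertices within distance $2r$ of the poles. For a type $t$, let $\deg t$ be the sum of the degrees of the pending vertices, and put
\[
Y_t(x,f)=\sum_{A\text{ of type }t}\frac{x^{|A|}}{|A|!}\prod_{v\text{ settled}}\bigl(1+f(A,v)\bigr).
\]

Suppose that a rule builds $A$ from constituents of types $t_1,\dots,t_j$. A settled vertex of a constituent keeps its ball of radius $r$. Let $V^*$ be the set of vertices that are pending in a constituent but settled in $A$. The balls of radius $r$ around these vertices, and the ball of radius $2r$ around the poles of $A$, lie in the union of the graphs $t_i$. Hence the rule and the $t_i$ determine the type $t$ of $A$ and the values $f(A,v)$ for $v\in V^*$. Furthermore,
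\begin{equation}\label{eqdeg}
\deg t+\deg V^*=\sum_i\deg t_i .
\end{equation}
It follows that $Y=(Y_t)$ is the solution, obtained by iteration from $0$, of a system
\begin{equation}\label{eqsys}
Y=\Phi(x,f,Y).
\end{equation}
For the single edge $\Phi_t=1$. Otherwise, $\Phi_t$ is a sum over the applications of the rules that produce $t$. Each term is $\prod_iY_{t_i}\prod_{v\in V^*}(1+f(A,v))$, multiplied by $x$ for every new ordinary vertex, by the factor of the rule, and by the usual symmetry factor of labelled counting.

Let $\ell^1_\delta$ be the space with norm $\sum_t|Y_t|e^{\delta\deg t}$, and write $\vartheta=\|f\|_\delta/(1-e^{-\delta})$. For $\deg v\ge1$ we have
\begin{equation}\label{eqf}
|f(A,v)|\le\vartheta\,(e^{\delta\deg v}-1).
\end{equation}
Let $\vartheta<1$. By \eqref{eqdeg} and \eqref{eqf}, each single way of gluing $j$ constituents is a $j$-linear map of norm at most $1$ on $\ell^1_\delta$. So the parts of $\Phi$ that come from (C), (B), (S) and (P) are bounded by entire functions of $|x|$ and $\|Y\|$. Only the part $\Phi_{\mathcal H}$ that comes from (H) can be singular. We put
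\[
\xi=x\sum_{t\in\mathcal C}Y_t,\qquad u=\sum_{t\in\mathcal N}Y_t .
\]
For $f=0$, the coordinates of $\Phi_{\mathcal H}$ add up to $\frac12H(\xi,u,0)$.

\subsection{The Unweighted System}

Let $Y^0=Y(\rho,0)$, and let $\xi_0,u_0$ be the corresponding values of $\xi,u$. Let $J=D_Y\Phi(\rho,0,Y^0)$ be the non-negative matrix that is obtained by termwise differentiation. We put $s=2r+1$, and we take $\eps$ from Proposition~\ref{Pro1} for these values of $s$ and $\xi_0$.

\begin{lemma}\label{LeBase}
\begin{enumerate}
\item[(a)] The vectors $Y^0$ and $\partial_xY(\rho,0)$ lie in $\ell^1$, and $J$ is a bounded operator on $\ell^1$ with spectral radius less than $1$.
\item[(b)] We have $u_0=u_c(\xi_0)$.
\item[(c)] We have $Y^0\in\ell^1_\delta$ for all small $\delta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Complete the poles of a piece to a $K_4$ by adding new vertices and the missing edges. The result is a connected planar graph of minimum degree at least $d_0$. The piece can be recovered from one of the new vertices, which has degree $3$, and a bounded amount of further information. By \eqref{eqknown}, there are thus $O(n^{-5/2}\rho^{-n}n!)$ pieces of size $n$. Hence $\sum_A(|A|+1)\rho^{|A|}/|A|!<\infty$, which is the first claim.

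Let $e_t$ be the unit vector at $t$. Then $Y_t^0\,\|J^ke_t\|_1$ is the total weight of the decomposition trees with a distinguished node of type $t$ at depth $k$. By the bound just proved, its sum over $k$ is finite. So $\|J^ke_t\|_1\to0$ for each $t$.

We need this convergence uniformly in $t$. Within a class, $\|J^ke_t\|_1$ depends on $t$ only through the degrees of its poles. These enter the conditions $\deg\ge d_0$ and, if $t$ is the type of a network, at most one factor $1/\deg o$. In each class other than $\mathcal E$, fix a type $t^*$ whose poles have degree at least $3$. Replacing $t$ by $t^*$ preserves all the conditions, and decreases the factor $1/\deg o$ by at most a bounded ratio. Thus $\|J^ke_t\|_1\le C\|J^ke_{t^*}\|_1$, with $C$ independent of $t$ and $k$. Therefore the operator norm of $J^k$ on $\ell^1$ is finite and tends to $0$.

(b) Since $H(\xi_0,u_0,0)$ is finite, we have $u_0\le u_c(\xi_0)$. If the inequality were strict, then $\Phi(\cdot,0,\cdot)$ would converge near $(\rho,Y^0)$ in $\ell^1$. By (a) and Lemma~\ref{LePos}, $Y(x,0)$ would converge for some $x>\rho$, contrary to \eqref{eqknown}.

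(c) Define the cluster weight $\kappa'$ to be $e^{\eps\deg B_s(\Gamma)}$ if $\Gamma$ is a pair of adjacent vertices, and $0$ otherwise. By (b) and Proposition~\ref{Pro1}, the derivative $D_\kappa F(\xi_0,u,0)[\kappa']$ stays bounded as $u\uparrow u_0$. That is,
\begin{equation}\label{eqnear}
\sum_T\frac{\xi_0^{|V(T)|}u_0^{|E(T)|}}{|V(T)|!}\sum_{o_1o_2\in E(T)}e^{\eps\deg B_s(\{o_1,o_2\})}<\infty .
\end{equation}
In rule (H), call a slot \emph{near} if it belongs to $T[B_s(\{o_1,o_2\})]$. There are at most $\deg B_s(\{o_1,o_2\})$ near slots. Call an $\mathcal E$-node of a decomposition tree \emph{exposed} if the path from the root to this node passes only through near slots at the $\mathcal H$-nodes.

Let $\widetilde Y(y)$ count the decomposition trees at $x=\rho$ and $f=0$, with $y$ marking the exposed nodes. It solves the system that we get from \eqref{eqsys} by inserting $Y^0$ into all slots that are not near, and by giving the single edge the value $y$. By \eqref{eqnear}, this system converges near $(1,Y^0)$ in $\ell^1$, and its derivative there is at most $J$. By Lemma~\ref{LePos}, $\widetilde Y(y)\in\ell^1$ for some $y>1$.

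A pending vertex of a piece is also pending in each constituent that contains it, and in rule (H) such a constituent occupies a near slot. So every edge with a pending end corresponds to an exposed node. There are at least $\frac12\deg t$ such edges, and (c) follows for $e^{2\delta}\le y$.
\end{proof}

\subsection{The Polyhedral Term}

We now show that averaging over the contents of the slots turns $f$ into a small cluster weight.

\begin{lemma}\label{LePhi}
Let $\delta>0$ be small enough. As a series with values in $\ell^1_\delta$, for the norms $\|f\|_\delta$ and $\ell^1_\delta$ on its arguments, $\Phi$ has a $3/2$-singularity at $(\rho,0,Y^0)$ along the points $(x,0,Y)$ with $x>0$, $Y\ge0$ and $u<u_c(\xi)$. At these points $\Theta=u_c(\xi)-u$.
\end{lemma}

\begin{proof}
It suffices to treat $\Phi_{\mathcal H}$. We equip each vertex slot with the complex measure $(xY_t/\xi)_{t\in\mathcal C}$. We equip each edge slot with $(Y_t/u)_{t\in\mathcal N}$, averaged over the two orientations. These measures $\nu$ have total mass $1$, and we write $\mathbf E$ for integration with respect to their product. By Lemma~\ref{LeBase}(c) and dominated convergence, for every small $\delta$ we have
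\begin{equation}\label{eqTV}
\sum_t|\nu(t)|\,e^{\delta\deg t}\le e^{\eps}
\end{equation}
for all $(x,Y)$ in a neighbourhood of $(\rho,Y^0)$.

Let $\psi$ be a function on types with $|\psi(t)|\le e^{\delta\deg t}$. With $A$ denoting the result of rule (H), we have
\[
\sum_{t\in\mathcal H}\psi(t)\Phi_t=\sum_T\frac{\xi^{|V(T)|-2}u^{|E(T)|-1}}{|V(T)|!}
\sum_{(o_1,o_2)}\mathbf E\Bigl[\psi(\operatorname{type}A)\sum_{\Sigma\subseteq V^*}\prod_{v\in\Sigma}f(A,v)\Bigr].
\]
Every $v\in V^*$ belongs to one slot, if we assign the vertices of $T$ to their own vertex slots. The \emph{support} of $v$ consists of the two ends of this slot if it is an edge, and of the slot itself if it is a vertex. We group the sets $\Sigma$ according to the set $S\subseteq V(T)$ formed by $o_1$, $o_2$ and the supports of all $v\in\Sigma$. Let $\Gamma_0$ be the cluster of $S$ that contains the poles.

Each support lies in one cluster, so the sum over $\Sigma$ factors over the clusters of $S$. We include $\psi(\operatorname{type}A)$ in the factor of $\Gamma_0$. Since $s=2r+1$, the factor of a cluster $\Gamma$ can be computed from $T[B_s(\Gamma)]$ and the contents of its slots. These sets of slots are disjoint, so the integral factors as well. For $\Gamma\ne\Gamma_0$ the set $B_s(\Gamma)$ contains no pole, and the integral of the factor is a number $\kappa(\Gamma)$ that only depends on the shape of $\Gamma$. Let $\kappa_\psi(\Gamma_0)$ be the integral of the factor of $\Gamma_0$, summed over all choices of the oriented edge $(o_1,o_2)$ within $\Gamma_0$. This also depends only on the shape. We obtain
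\begin{equation}\label{eqkey}
\sum_{t\in\mathcal H}\psi(t)\Phi_t=\xi^{-2}u^{-1}\,D_\kappa F(\xi,u,\kappa)[\kappa_\psi].
\end{equation}

A support has at most two vertices. So the part of $\Sigma$ that belongs to $\Gamma$ has at least $|\Gamma|/2$ elements, or at least $(|\Gamma|-2)/2$ if $\Gamma=\Gamma_0$. Let $\vartheta\le1$. By \eqref{eqf} and the degree count that gave \eqref{eqdeg}, the factor of $\Gamma$ is bounded by the corresponding power of $\vartheta$ times $\prod e^{\delta\deg t_i}$. Here the product is over the slots of $T[B_s(\Gamma)]$, of which there are at most $\deg B_s(\Gamma)$. By \eqref{eqTV},
\[
|\kappa(\Gamma)|\le\vartheta^{|\Gamma|/2}e^{\eps\deg B_s(\Gamma)},\qquad
|\kappa_\psi(\Gamma)|\le6|\Gamma|\,\vartheta^{(|\Gamma|-2)/2}e^{\eps\deg B_s(\Gamma)},
\]
and $\kappa_\psi(\Gamma)=0$ if $|\Gamma|=1$. For $\sqrt\vartheta<\eps/2$, both $\kappa$ and $\kappa_\psi$ are therefore bounded in $\|\cdot\|_\eps$, uniformly in $\psi$. Their coordinates are analytic in $(x,f,Y)$, so they are analytic near $(\rho,0,Y^0)$. Moreover, $\kappa=0$ when $f=0$.

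For non-negative arguments and $\psi(t)=e^{\delta\deg t}$, all terms above are non-negative. So \eqref{eqkey} and Proposition~\ref{Pro1} show that $\Phi_{\mathcal H}$ converges near the points in the statement. This also justifies \eqref{eqkey} for complex arguments near these points.

Differentiating the expansion of $F$ with respect to $\kappa$ gives a $3/2$-singularity. Hence $\Phi_t=g_t+h_t\Theta^{3/2}$ with $\Theta=u_*(\xi,\kappa)-u$. Since $\kappa_\psi$ is linear in $\psi$, the sums $\sum\psi(t)g_t$ and $\sum\psi(t)h_t$ are bounded in a fixed neighbourhood of $(\rho,0,Y^0)$, uniformly over all finitely supported $\psi$ as above. Thus $(g_t)$ and $(h_t)$ are bounded, and hence analytic, with values in $\ell^1_\delta$.
\end{proof}

\subsection{Singularity Analysis}

\begin{lemma}\label{LeY}
There exist $\delta,\theta,\tau>0$ and an analytic function $\rho(f)$ with $\rho(0)=\rho$ such that the following holds for $\|f\|_\delta<\theta$. The series $Y(\cdot,f)$ has an analytic continuation to
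\[
\{|x|<\rho+\tau\}\setminus\bigl(\rho(f)+[0,\infty)\bigr),
\]
which is bounded in $\ell^1_\delta$ uniformly in $f$. Near $x=\rho$ it equals $g(x,f)+h(x,f)(\rho(f)-x)^{3/2}$, where $g$ and $h$ are analytic near $(\rho,0)$.
\end{lemma}

\begin{proof}
For $0<x<\rho$, the point $(x,0,Y(x,0))$ satisfies $u<u_c(\xi)$. It tends to $(\rho,0,Y^0)$ as $x\uparrow\rho$. By Lemma~\ref{LePhi}, $D_Y\Phi$ converges in operator norm along these points, and by monotone convergence the limit is $J$. So $J$ is bounded on $\ell^1_{\delta_1}$ for some $\delta_1>0$. For $0<\delta<\delta_1$, H\"older's inequality gives
\[
\|J^k\|_{\ell^1_\delta}\le\|J^k\|_{\ell^1}^{1-\delta/\delta_1}\,\|J^k\|_{\ell^1_{\delta_1}}^{\delta/\delta_1}.
\]
By Lemma~\ref{LeBase}(a) we can fix $k$, and then a small $\delta$, such that this is less than $1$. Then $J$ has spectral radius less than $1$ on $\ell^1_\delta$. The same holds for every matrix whose entries are dominated by those of $J$.

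By Lemma~\ref{LePos}, $Y$ converges near $(x,0)$ for $x$ slightly below $\rho$, and hence for all $|x|<\rho$. Along $(x,0,Y(x,0))$ we have $\Theta=u_c(\xi(x))-u(x)$. Its derivative tends to $u_c'(\xi_0)\xi'(\rho)-u'(\rho)$, which is negative because $u_c$ is decreasing. So Lemma~\ref{LeImp} applies to $\Psi=\Phi-Y$ and gives the local representation.

Now let $|x_1|=\rho$ and $x_1\ne\rho$. Consider a chain of $2r+1$ copies of $K_4$, glued at cut vertices, with the pole at one end. At the other end, attach a wheel with either three or four spokes. These two members of $\mathcal C$ have the same type $t$ and consecutive sizes. Hence $|Y_t(x_1,0)|<Y^0_t$, and so $|Y(x_1,0)|\le Y^0-\gamma e_t$ for all small $\gamma>0$.

The point $(\rho,0,Y^0-\gamma e_t)$ has $u=u_0$ and $\xi<\xi_0$, so it satisfies $u<u_c(\xi)$. By Lemma~\ref{LePhi}, $\Phi$ converges near this point, and therefore also near $(x_1,0,Y(x_1,0))$. At the latter point $|D_Y\Phi|\le J$. The implicit function theorem gives a unique analytic solution of \eqref{eqsys} near it. Since $Y(\cdot,0)$ is continuous on the closed disc, this solution continues $Y$ to a product neighbourhood of $(x_1,0)$.

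Finitely many such neighbourhoods, together with one of $(\rho,0)$, cover the circle $|x|=\rho$. All the continuations agree with the series near the points $(x,0)$ with $|x|<\rho$. By the identity theorem they fit together on the slit disc if $\tau$ and $\theta$ are small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th2}]
Let $C(x,f)=\sum_nC_n(f)x^n/n!$. Then
\[
\partial_xC(x,f)=\sum_tY_t(x,f)\prod_{v\text{ pending}}\bigl(1+f(t,v)\bigr),
\]
where the sum is over the types in $\mathcal C$ whose pole has degree at least $d_0$. By \eqref{eqf}, the right-hand side is an analytic function of $f$ and $Y\in\ell^1_\delta$, bounded by $\|Y\|$ for $\vartheta\le1$. So $\partial_xC$ has the properties stated in Lemma~\ref{LeY}. By Lemma~\ref{LeInt}, $C$ has them with the exponent $5/2$. The same is then true of $e^{C(x,f)}=\sum_nG_n(f)x^n/n!$.

The transfer theorem of Flajolet and Odlyzko \cite{FO} applies uniformly in $f$. It gives
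\[
C_n(f)=n^{-7/2}\rho(f)^{-n}\,n!\,\bigl(\tilde c(f)+O(1/n)\bigr)
\]
with $\tilde c$ analytic, and the same formula for $G_n(f)$ with $c(f)=\tilde c(f)\,e^{C(\rho(f),f)}$. By \eqref{eqknown} we have $\tilde c(0)>0$. It remains to decrease $\theta$ so that $\rho$, $c$ and $\tilde c$ stay close to their values at $f=0$.
\end{proof}

If isolated vertices are allowed for $d_0=1$, then $e^{C(x,f)}$ is multiplied by $e^x$, and $c(f)$ is multiplied by $e^{\rho(f)}$.

\begin{proof}[Proof of \eqref{eqTh1} and of Theorem~\ref{Th3}]
Apply Theorem~\ref{Th2} with $r=1$. Choose $\Delta_0\ge8$ such that $e^{-\delta\Delta_0}<\theta/2$ for each of the three values of $d_0$. Let $f_D(G,v)=-1$ if $\deg v>\Delta_0$ and $\deg v\notin D$, and let $f_D(G,v)=0$ otherwise. Then $\|f_D\|_\delta<\theta/2$ and $G_{D,n}=G_n(f_D)$. Likewise, $C_n(f_D)$ counts the connected graphs. The constants are non-zero, and they are positive because the counts are non-negative.

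For Theorem~\ref{Th3}, take $d_0=1$ and the given $r$, and choose $\Delta$ with $e^{-\delta\Delta}<\theta$. If $n_r$ is large enough, every member of $\mathcal F$ has a vertex of degree at least $\Delta$. Let $f(G,v)=-1$ if $\deg v\ge\Delta$ and $v$ lies in a copy (or an induced copy) of a member of $\mathcal F$, and let $f(G,v)=0$ otherwise. This function is $r$-local and satisfies $\|f\|_\delta<\theta$. The product $\prod_v(1+f(G,v))$ is the indicator of the graphs to be counted.
\end{proof}

\section{Central Limit Theorem}\label{sec5}

It remains to prove the second part of Theorem~\ref{Th1}.

\subsection{Convergence}

By Theorem~\ref{Th2}, for large $n$ the function $L_n(f)=\log(G_n(f)/G_n(0))$ is analytic on the ball $\|f\|_\delta<\theta$. It satisfies
\[
L_n(f)=n\log\bigl(\rho(0)/\rho(f)\bigr)+O(1)
\]
uniformly. Let $\chi_d$ be the indicator function of $\deg v=d$. For finitely many small numbers $\zeta_d$, $d\in D$, we have
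\[
\log\mathbb E\exp\Bigl(\sum_d\zeta_dX_n^{(d)}\Bigr)=L_n\Bigl(f_D+\sum_d(e^{\zeta_d}-1)\chi_d\Bigr)-L_n(f_D).
\]
By Cauchy's estimates, each joint cumulant of the $X_n^{(d)}$ is therefore a constant multiple of $n$, up to an error $O(1)$. This gives the expansions of the mean and the variance, and Gaussian limits for all finite-dimensional marginals.

The function $\zeta\mapsto L_n(f_D+\zeta\chi_d)$ is analytic and $O(n)$ on the disc $|\zeta|<\frac\theta2e^{\delta d}$, uniformly in $d$. The sum of its first two derivatives at $0$ is the variance of $X_n^{(d)}$. So this variance is $O(ne^{-\delta d})$, uniformly in $d$. Hence the normalised vector is tight in $\ell^2$, and it converges weakly to a Gaussian limit.

\subsection{Positivity of Mean and Variance}

Fix $d\in D$. We construct two rooted connected planar graphs $A_0$ and $A_1$ with the same number $k$ of vertices. When they are attached to another graph by a bridge at the root, all their degrees will lie in $D$, and $A_1$ will have more vertices of degree $d$ than $A_0$.

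For $d\ge7$, let $A_1$ be the wheel with $d$ spokes, rooted on the rim. Let $A_0$ be the third power of the path with $d+1$ vertices, rooted at an end. This graph is planar, and its degrees lie between $3$ and $6$.

For $d\le6$, start from the wheel with seven spokes and hub $v'$, rooted on the rim. To obtain $A_1$, join another rim vertex by a bridge to
\begin{itemize}
\item a single vertex $v$, if $d=1$;
\item a triangle, one of whose other two vertices is called $v$, if $d=2$;
\item the rim of a wheel with $d$ spokes and hub $v$, if $3\le d\le6$.
\end{itemize}
Let $A_0=A_1+vv'$. This graph is planar, and its degrees are admissible because $\Delta_0\ge8$.

A \emph{site} of a graph is a set of $k$ vertices, in a component with more than $2k$ vertices, that is left by exactly one edge and induces a copy of $A_0$ or $A_1$ rooted at the end of this edge. Two sides of bridges in the same component are nested, are disjoint, or cover that component. So distinct sites are disjoint, and changing the copy at one site does not change the set of sites.

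Condition on the sites and on all edges that do not lie within a site. The copies at the sites are then independent, and each is of either kind with a fixed positive probability. Hence both the mean and the variance of $X_n^{(d)}$ are at least a constant multiple of the expected number of sites.

A connected planar graph with $n-k$ vertices and degrees in $D$ has at least $(n-k)/7$ vertices of degree at most $6$. For large $n$, attaching $A_0$ to any of them creates a site and keeps all degrees in $D$. So the expected number of sites is at least
\[
\binom nk\,\frac{n-k}{7}\,\frac{C_{n-k}(f_D)}{G_n(f_D)} .
\]
By Theorem~\ref{Th2}, this is of order $n$. Therefore $\mu_d>0$ and $\sigma_d>0$, which completes the proof of Theorem~\ref{Th1}.

\end{document}
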